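\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\R}{{\bf R}}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}

\title[Generic Lorentzian scattering rigidity]{Scattering rigidity for generic Lorentzian metrics of finite smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
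We study the recovery of a time dependent Lorentzian metric on $\R^{1+n}$, $n\ge3$, from the scattering relation of its light rays. This is the nonlinear problem behind the light ray transform. For every $k\ge4$, we show that a generic $C^k$ metric, and almost every metric for a class of Gaussian measures, is determined among all $C^k$ metrics up to a diffeomorphism and a conformal factor. No smallness is assumed, and conjugate points are allowed. In their absence the recovery is almost surely H\"older stable. We also show that the light ray transform of a single unknown rough source determines the conformal class of an unknown smooth metric.
\end{abstract}
\maketitle

\section{Introduction}

Let $g$ be a Lorentzian metric on $\R^{1+n}$, $n\ge3$, for which $\d t$ is timelike and which is Minkowskian outside a bounded convex open set $\Omega$. Every light ray (null geodesic) of $g$ arrives along one straight line and leaves along another. The map $S_g$ taking the first line to the second is the \emph{scattering relation}. The scattering rigidity problem asks whether
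\begin{equation}\label{1.1}
S_{\tilde g}=S_g\quad\Longrightarrow\quad \Psi^*\tilde g=m\,g
\end{equation}
with a function $m>0$ and a diffeomorphism $\Psi$ equal to the identity outside $\Omega$. This is the Lorentzian counterpart of lens rigidity. It appears in cosmology \cite{LOSU18}, in travel time tomography of media that change in time \cite[Section~5.2]{LOSU20}, and in the inverse problem for the wave equation, whose Dirichlet-to-Neumann map determines the scattering relation \cite{SY}.

The linearization of the problem is the light ray transform of symmetric two-tensors \cite{S24}. Lassas, Oksanen, Stefanov and Uhlmann \cite{LOSU20} analyzed the scalar transform as a Fourier Integral Operator. They proved that it recovers spacelike singularities when there are no conjugate points, and observed that it does not see the timelike ones. The linear problem is therefore severely unstable, see \cite{BMO}, and the perturbation argument that gives local rigidity of generic simple Riemannian metrics \cite{SU05} is not available. Injectivity of the transform is known, under geometric conditions, for analytic metrics \cite{S17} and for stationary ones \cite{FIO,OPS}. The nonlinear problem has been solved for classes of stationary metrics \cite{S24} and locally for analytic metrics \cite{S24b}; see also \cite{ES,PW}. For general metrics it is stated as open in \cite{S24}. The recent uniqueness theorem near the Minkowski metric in \cite{ORS} uses solutions of the wave equation, not only their rays.

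We prove \eqref{1.1} for typical metrics of finite smoothness. \emph{For each $k\ge4$ there is a residual set of $C^k$ metrics $g$ such that \eqref{1.1} holds for every $C^k$ metric $\tilde g$.} The same is true for almost every $g$ obtained by adding to an arbitrary $C^k$ metric a Gaussian field with a suitable power law spectrum. This is Theorem~\ref{thm_main}. The two metrics need not be close to each other or to the Minkowski one, and both may have conjugate points. If the random metric has no conjugate points, its recovery is H\"older stable (Theorem~\ref{thm_stab}), in spite of the instability of the linearization at smooth metrics. We are not aware of an earlier result that establishes \eqref{1.1} for a dense set of time dependent metrics.

The proof uses the canonical relation of \cite{LOSU20} in the opposite direction. There the metric is known, and the relation locates the singularities of a function. Here the singularities of the data reveal the relation, and the relation reveals the metric. The light rays through a point form a sphere in the space of rays, called the sky of the point. For \emph{every} $C^k$ metric, $S_g$ has almost $2k-3$ derivatives, in a microlocal sense, away from the conormals to the skies. For a \emph{typical} one it is less regular at each such conormal. When $n\ge3$ these conormals form a thin set, and the skies can be reconstructed from it.

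That last step applies to smooth metrics as well. It shows that the wave front set of the light ray transform of one unknown rough source, observed on an open set of rays, determines the conformal class in the region that is seen (Theorem~\ref{thm_source}). The passive imaging theorem of Kurylev, Lassas and Uhlmann \cite{KLU} requires point sources to be observed separately. Here they are superposed in one function, although we exclude conjugate points and \cite{KLU} does not.

Several ingredients come from elsewhere. The description of a spacetime by its skies follows Low \cite{Low}, and positive curves of Lagrangian subspaces follow Arnold \cite{Ar}. The near doubling of regularity is an instance of the principle of Rauch \cite{Ra} and Bony \cite{Bo}. The use of one realization of a rough random field has a precedent in \cite{LPS}. Lemma~\ref{lem_inj} is a perturbation argument in the manner of \cite{KT}.

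Roughness is essential to the method. Smooth metrics form a meager set in $C^k$, and Theorems~\ref{thm_main} and \ref{thm_stab} do not decide \eqref{1.1} for a smooth $g$. The case $n=2$ is not covered either.

Section~\ref{sec_M} describes the skies of Minkowski space and proves two lemmas of linear symplectic geometry. Section~\ref{sec_L} treats general metrics and ends with the main theorem. Stability is proved in Section~\ref{sec_stab}. Section~\ref{sec_app} gives applications to partial data, to an unknown source, and to time dependent sound speeds.

\section{The Minkowski case}\label{sec_M}

\subsection{Light rays and skies}
Let $\M=\R^n\times S^{n-1}\subset\R^{2n}$. A point $z=(x,\theta)$ of $\M$ labels the light ray $t\mapsto(t,x+t\theta)$. The contact form $\theta\cdot\d x$ has the kernel
\[
D_z=\{(\delta x,\delta\theta);\ \delta x,\delta\theta\in\theta^\perp\}.
\]
We give $D_z$ the Euclidean inner product of $\R^{2n}$, the complex structure $\jmath(\delta x,\delta\theta)=(-\delta\theta,\delta x)$, and the symplectic form $\omega(J,K)=\langle\jmath J,K\rangle$. Up to sign, $\omega$ is the differential of the contact form. If $\ell\subset D_z$ is Lagrangian, then $\jmath\ell$ is its orthogonal complement in $D_z$. Hence
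\begin{equation}\label{proj}
\text{the projection of $\jmath J$ to $\ell$ has length $\dist(J,\ell)$},\qquad J\in D_z.
\end{equation}

The sky of the point $(t,x+t\theta)$ is the sphere of all rays through it. Its tangent space at $z$ is the Lagrangian subspace
\[
\ell_t=\{(-tv,v);\ v\in\theta^\perp\}.
\]
The covectors annihilating some $\ell_t$ form the range of the canonical relation of the light ray transform, see \cite[Section~2.3]{LOSU20}. The union of the $\ell_t$ has dimension $n$, while $\dim D_z=2n-2$. For $n\ge3$ it is thus a thin set. We show next that such a union determines the curve $t\mapsto\ell_t$.

\subsection{Positive curves of Lagrangian subspaces}
Write $\dist(\ell,\ell')$ for the maximum of $\dist(J,\ell')$ over unit vectors $J\in\ell$. The velocity of a $C^2$ curve $[0,T]\ni t\mapsto\ell_t$ of Lagrangian subspaces of $D_z$ is the quadratic form
\[
Q_t(J(t))=\omega(J(t),\dot J(t))
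\]
on $\ell_t$, where $J(s)\in\ell_s$ is any $C^1$ curve. The curve is \emph{positive} if $Q_t$ is positive definite for all $t$. Write $\ell_t=U_t\ell_0$ with $U_t$ unitary, and define the continuous \emph{angle} $\vartheta$ by
\[
(\det U_t)^2=e^{i\vartheta(t)},\qquad\vartheta(0)=0.
\]
Then $\dot\vartheta=2\tr Q_t$, so the angle increases along a positive curve. We set $\Theta=\vartheta(T)$.

In this section, constants depend on $n$, $T$, the $C^2$ norms of the curves, and a positive lower bound for their velocities.

\begin{lemma}\label{lem_union}
Let $\tilde\ell_t$ be a positive curve and $\ell$ a Lagrangian subspace.

(a) There are only finitely many $t$ with $\ell\cap\tilde\ell_t\ne\{0\}$.

(b) Let $\eps\ge0$. If every unit vector of $\ell$ is within distance $\eps$ of $\bigcup_t\tilde\ell_t$, then $\dist(\ell,\tilde\ell_t)\le C\eps$ for some $t$.
\end{lemma}

\begin{proof}
We may assume that $\eps$ is small. Call $(J,t)$ good if $J\in\ell$, $|J|=1$ and $\dist(J,\tilde\ell_t)\le\eps$. Let $(J,t)$ and $(J',t')$ be good, and choose $K\in\tilde\ell_t$, $K'\in\tilde\ell_{t'}$ within $\eps$ of $J$, $J'$. Since $\omega(J,J')=0$, we have $|\omega(K,K')|\le3\eps$. On the other hand, let $K(s)$ be the projection of $K$ to $\tilde\ell_s$. Then
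\[
\omega(K,K')=\omega(K-K(t'),K')=(t'-t)\big(\tilde Q_t(K)+O(|K-K'|+|t-t'|)\big).
\]
Thus $|t-t'|\le C\eps$ whenever $|J-J'|+|t-t'|$ is less than a fixed small constant. Cover the set of all pairs by a bounded number of sets of that diameter. We obtain times $t_1,\dots,t_N$, with $N\le C$, such that every good pair has $|t-t_j|\le C\eps$ for some $j$. For $\eps=0$ this proves (a).

Under the hypothesis of (b), the unit sphere of $\ell$ is covered by the sets $\{\dist(J,\tilde\ell_{t_j})\le C\eps\}$. If $d_j=\dist(\ell,\tilde\ell_{t_j})>0$, the $j$th set lies in a slab of width $C\eps/d_j$ around a hyperplane of $\ell$, so it has measure at most $C\eps/d_j$. Therefore $d_j\le C\eps$ for some $j$.
\end{proof}

Given two positive curves, we match their parameters by the increasing diffeomorphism $\tau$ of $[0,T]$ defined by
\begin{equation}\label{tau}
\tilde\vartheta(\tau(t))/\tilde\Theta=\vartheta(t)/\Theta.
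\end{equation}

\begin{lemma}\label{lem_wind}
Let $\ell_t$ and $\tilde\ell_t$ be positive curves with $\ell_0=\tilde\ell_0$, and let $t\mapsto\ell_t$ be injective. Suppose that $|\Theta-\tilde\Theta|\le\eps$ and that each $\ell_t$ is within distance $\eps$ of some $\tilde\ell_{t'}$. Then
\[
\dist(\ell_t,\tilde\ell_{\tau(t)})\le C\eps,\qquad 0\le t\le T.
\]
Here $C$ also depends on the Lipschitz constant of the inverse of $t\mapsto\ell_t$.
\end{lemma}

\begin{proof}
It is enough to consider small $\eps>0$. Parameterize the curves by their angles, as $\ell(u)$, $0\le u\le\Theta$, and $\tilde\ell(u)$, $0\le u\le\tilde\Theta$. The square of the determinant is a Lipschitz function on the Lagrangian Grassmannian. Hence
\begin{equation}\label{mod}
\dist(u-u',2\pi\mathbf Z)\le C\dist(\ell(u),\tilde\ell(u')).
\end{equation}

We claim that each $\tilde\ell(u_0)$ is within $C\eps$ of the curve $\ell$. Suppose that its distance exceeds $K\eps$, with $K$ a large constant. After moving $u_0$ by at most $cK\eps$, the distance still exceeds $K\eps/2$, and the coset $u_0+2\pi\mathbf Z$ stays at distance at least $cK\eps/10$ from $0$, $\Theta$ and $\tilde\Theta$. This coset then meets $[0,\Theta]$ and $[0,\tilde\Theta]$ in the same finite set $U$. By \eqref{mod}, for every $u\in U$ there is $u'\in U$ with $\dist(\ell(u),\tilde\ell(u'))\le C\eps$. The points $\ell(u)$, $u\in U$, are separated by a fixed distance, so $u\mapsto u'$ is injective. It is therefore onto $U$, and in particular takes the value $u_0$. For large $K$ this is a contradiction.

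By the claim, we can choose $h(u)\in[0,\Theta]$ with $\dist(\ell(h(u)),\tilde\ell(u))\le C\eps$, and $h(0)=0$. Since $\ell$ is a bi-Lipschitz embedding, $|h(u)-h(u')|\le C(|u-u'|+\eps)$. By \eqref{mod}, $h(u)-u$ is within $C\eps$ of $2\pi\mathbf Z$. It cannot jump from one multiple of $2\pi$ to another, so $|h(u)-u|\le C\eps$ for all $u$. The lemma follows.
\end{proof}

\section{The Lorentzian case}\label{sec_L}

Fix $n\ge3$, an integer $k\ge4$, and a bounded convex open set $\Omega\subset\R^{1+n}$ whose closure lies in $\{0<t<T\}$.

\subsection{The scattering relation}
After multiplication by a positive function, a metric for which $\d t$ is timelike takes the form
\[
g=-\d t^2+a_{ij}(\d x^i-\beta^i\d t)(\d x^j-\beta^j\d t),
\]
where $(a_{ij})$ is the inverse of a positive definite matrix $a=(a^{ij})$. We identify $g$ with the pair $(\beta,a)$. Sums and norms of metrics refer to this pair.

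Let $X^k$ be the Banach space of $C^k$ pairs on $\R^{1+n}$ that vanish outside $\Omega$. It is separable, and $C_0^\infty(\Omega)$ is dense in it because $\Omega$ is convex. Our class of metrics is the open subset
\[
\G^k=\{(\beta,a)\in(0,\Id)+X^k;\ a>0\}
\]
of an affine space. It is the union of the interiors of the closed convex sets
\[
\B_R=\{g\in\G^k;\ \|g\|_{C^k}\le R,\ a\ge R^{-1}\Id\}.
\]
Constants below may depend on $R$, but not on the metrics in $\B_R$. Objects associated with a second metric $\tilde g$ carry a tilde.

Light rays parameterized by $t$ are the projections of the integral curves of the Hamiltonian
\[
H(t,x,\xi)=\beta\cdot\xi+(a^{ij}\xi_i\xi_j)^{1/2}.
\]
With $\theta=\xi/|\xi|$, they solve the equation on $\M$ given by the time dependent vector field
\[
V_g=(\p_\xi H,\ -\Pi_\theta\p_xH)|_{\xi=\theta},
\]
where $\Pi_\theta$ is the projection to $\theta^\perp$. This field is $C^{k-1}$ in $(t,x)$ but \emph{smooth in $\theta$}. Let $\phi_t$ be its flow from time $0$ to time $t$, and let $\pi(x,\theta)=x$. The ray with initial data $z$ and the scattering relation are
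\[
\gamma_z(t)=(t,\pi\phi_t(z)),\qquad S_g=\phi_T:\M\to\M\subset\R^{2n}.
\]

By Gronwall's inequality, the derivatives of $\phi_t(z)$ and $\phi_t^{-1}(z)$ in $(t,z)$ of orders $1,\dots,k-1$ are bounded. If $g$ is replaced by $g+b$, these maps change by $O(\|b\|_{C^1})$, and their differentials in $z$ change by $O(\|b\|_{C^2})$. The derivative of $S_g$ in the direction $b$ is
\begin{equation}\label{der}
S_g'b\,(z)=\int_0^T(B_tV')(t,\phi_t(z))\,\d t,\qquad B_t=\d(\phi_T\circ\phi_t^{-1}),
\end{equation}
where $V'=(\p_\xi H',-\Pi_\theta\p_xH')$ and $H'$ is the variation of $H$. The field $V'$ is $O(\|b\|_{C^1})$ and its gradient is $O(\|b\|_{C^2})$. Comparing \eqref{der} at $g$ and at $g+sb$, $0\le s\le1$, we get
\begin{equation}\label{taylor}
\|S_{g+b}-S_g-S_g'b\|_{L^\infty}\le C\|b\|_{C^1}\|b\|_{C^2}.
\end{equation}
These estimates use only the bounds defining $\B_R$, and not the condition on the support.

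By a \emph{Gaussian metric} we mean a Gaussian random element of $(0,\Id)+X^k$, with arbitrary mean, whose Cameron--Martin space contains $C_0^\infty(\Omega)$ and whose Cameron--Martin norm satisfies
\begin{equation}\label{CM}
\|b\|_{\rm CM}\le C\|b\|_{H^{\nu+(n+1)/2}},\qquad b\in C_0^\infty(\Omega),
\end{equation}
for some $\nu\in[k,2k-3)$. Almost sure statements refer to the event $g\in\G^k$.

For example, take any $g_*\in\G^k$, any $\eta>0$, and $k<\nu<2k-3$. Let $(e_j)$ be an orthonormal basis of the closure of $C_0^\infty(\Omega)$ in $H^{\nu+(n+1)/2}$, and let $s_j$ be independent standard normal variables. Then $g_*+\eta\sum s_je_j$ is a Gaussian metric. Its paths are $C^k$ by the Sobolev embedding and Kolmogorov's criterion.

We use one property of Gaussian measures, see \cite{Bog}. If $b_1,\dots,b_N$ are orthonormal in the Cameron--Martin space, then
\begin{equation}\label{split}
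g=g'+s_1b_1+\dots+s_Nb_N,
\end{equation}
where the $s_j$ are independent standard normal variables, independent of $g'$.

\subsection{Variations of the light rays}
The sky of $(t,x)$ is the sphere $\phi_t^{-1}(\{x\}\times S^{n-1})$. The tangent space at $z$ to the sky of $\gamma_z(t)$ is
\[
\ell_t(z)=\ker\d(\pi\circ\phi_t)(z).
\]
Two points $\gamma_z(t_1)$ and $\gamma_z(t_2)$ are conjugate exactly when $\ell_{t_1}(z)\cap\ell_{t_2}(z)\ne\{0\}$.

\begin{lemma}\label{lem_pos}
The map $(z,t)\mapsto\ell_t(z)$ is $C^{k-2}$, and $t\mapsto\ell_t(z)$ is a positive curve in $D_z$. The bounds are uniform for $g\in\B_R$ and $z\in\M$.
\end{lemma}

\begin{proof}
The flow of $H$ preserves $\xi\cdot\d x$. Hence $\d\phi_t$ preserves $D$ and multiplies $\omega$ by a positive function. As $\ell_t$ is the preimage of $\{0\}\times\theta^\perp$, it is Lagrangian. Linearizing $\dot x=\p_\xi H$ at $\phi_{t_0}(z)=(x,\theta)$, we find that $\d\phi_{t_0}\ell_t$ consists of the vectors
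\[
\big(-(t-t_0)\,\p_\xi^2H\,v+O(|t-t_0|^2|v|),\ v\big),\qquad v\in\theta^\perp.
\]
So $Q_{t_0}$ corresponds to a positive multiple of $\p_\xi^2H$, which is positive definite on $\theta^\perp$.
\end{proof}

We write $\vartheta(z,t)$ and $\Theta(z)$ for the angles of this curve. For two metrics, $\tau(z,t)$ is defined by \eqref{tau}. It is bounded in $C^{k-2}$, and $\p_t\tau\ge c>0$.

\begin{lemma}\label{lem_out}
Let $g,\tilde g\in\B_R$, and let $d=\|S_g-S_{\tilde g}\|_{L^\infty}$ be small enough. Then $|\Theta-\tilde\Theta|\le Cd^{1/2}$ on $\M$. If $\gamma_z(t)\notin\Omega$, then
\[
\dist(\ell_t(z),\tilde\ell_t(z))+|\tau(z,t)-t|+|\gamma_z(t)-\tilde\gamma_z(t)|\le Cd^{1/2}.
\]
\end{lemma}

\begin{proof}
By interpolation, $\|S_g-S_{\tilde g}\|_{C^1}\le Cd^{1/2}$. Hence $\dist(\ell_T,\tilde\ell_T)\le Cd^{1/2}$, and $\Theta-\tilde\Theta$ is within $Cd^{1/2}$ of $2\pi\mathbf Z$. It is continuous on the connected manifold $\M$ and vanishes for distant rays. This gives the first claim.

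Let $\gamma_z(t)\notin\Omega$. By convexity, one of the two straight half-lines tangent to $\gamma_z$ at that point misses $\Omega$. Along it, both metrics agree with the Minkowski metric to order $k$, so it is a part of $\gamma_z$. If it is the past half, then $\phi_{t'}$ and $\tilde\phi_{t'}$ have the same value and differential at $z$ for $t'\le t$. If it is the future half, then $\phi_{t'}\circ\phi_T^{-1}$ and $\tilde\phi_{t'}\circ\tilde\phi_T^{-1}$ have the same value and differential at $S_g(z)$ for $t'\ge t$. In the latter case the values and differentials of $\phi_{t'}$ and $\tilde\phi_{t'}$ at $z$ differ by $O(d^{1/2})$. In both cases $\vartheta(z,t)-\tilde\vartheta(z,t)=O(d^{1/2})$, and the second claim follows.
\end{proof}

Conjugate points cannot be removed by a small perturbation. On a fixed ray, however, those of the maximal multiplicity $n-1$ can.

\begin{lemma}\label{lem_inj}
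Fix $z\in\M$. The curve $t\mapsto\ell_t(z)$ is injective on $[0,T]$ for a residual set of $g\in\G^k$, and almost surely for every Gaussian metric.
\end{lemma}

\begin{proof}
The map $(g,t)\mapsto\ell_t(z)$ is $C^1$, since $k\ge3$. Suppose that $\ell_{t_1}=\ell_{t_2}$ for some $g$ and $t_1<t_2$. For nearby $(g,t_1,t_2)$, let $F(g,t_1,t_2)\in\R^N$ be the difference of the coordinates of $\ell_{t_2}$ and $\ell_{t_1}$ in a chart of the Lagrangian Grassmannian. Here $N=n(n-1)/2\ge3$.

We show that $\p_gF$ is onto. Minkowski space has no conjugate points, so $\gamma_z(t)=(t,x(t))$ enters $\Omega$ between $t_1$ and $t_2$. By Lemma~\ref{lem_union}(a), we can choose $t_0\in(t_1,t_2)$ with $\gamma_z(t_0)\in\Omega$ and $\ell_{t_0}\cap\ell_{t_2}=\{0\}$. Let $G$ be a quadratic form on $\R^n$, and let $\chi_0\ge0$ have integral one and small support near $t_0$. Take $b=(0,ua)$, where $u\in C^k$ is supported near $\gamma_z(t_0)$ and
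\[
u(t,x)=\chi_0(t)\,G(x-x(t))\quad\text{near the ray}.
\]
This perturbation changes neither the ray nor $\ell_{t_1}$. Along the ray, the differential of $V'$ is $(\delta x,\delta\theta)\mapsto(0,-\chi_0(a^{ij}\theta_i\theta_j)^{1/2}\Pi_\theta G\,\delta x)$. By Duhamel's formula, the variation of $\ell_{t_2}$ is the quadratic form
\[
\ell_{t_2}\ni J\longmapsto\int\chi_0(t)\,w(t)\,G\big(\d(\pi\circ\phi_t)J\big)\,\d t,
\]
with a continuous $w>0$ independent of $\chi_0$ and $G$. The map $\d(\pi\circ\phi_{t_0})$ is injective on $\ell_{t_2}$. So, for narrow $\chi_0$, all quadratic forms on $\ell_{t_2}$ arise in this way, and $\p_gF$ is onto.

By density, $\p_gF$ is bijective on some $N$-dimensional subspace $\mathcal P\subset C_0^\infty(\Omega)$. Apply the implicit function theorem. Locally, the metrics in a given translate of $\mathcal P$ for which $F$ has a zero lie in the image of a $C^1$ map of the two variables $(t_1,t_2)$. They form a Lebesgue null set, because $N\ge3$. By separability, the metrics with a non-injective curve are thus covered by countably many closed sets, each of which meets every translate of some such $\mathcal P$ in a null set. Each of these sets is nowhere dense, and has probability zero by \eqref{split}.
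\end{proof}

\subsection{Regularity away from the skies}
Let $\nu$ be as in \eqref{CM}; for statements about residual sets take $\nu=k$. Fix $\sigma$ and $\delta>0$ with
\begin{equation}\label{par}
\nu+5n\delta<\sigma<(2k-3)(1-\delta),\qquad n\delta<1/2.
\end{equation}
Fix also $\chi\in C_0^\infty((-1,1))$ with $0\le\chi\le1$ and $\chi=1$ near $0$. For large $\lambda$ put $r=\lambda^{\delta-1}$. For $z\in\M$ and a unit vector $J\in D_z$, we test a function $S$ on $\M$ by
\[
\F_\lambda S(z,J)=r^{1-2n}\int_\M e^{-i\lambda\langle\jmath J,\,z'-z\rangle}\,\chi(|z'-z|/r)\,S(z')\,\d z'.
\]
Clearly $|\F_\lambda S|\le C\|S\|_{L^\infty}$. The point $z$ will always lie in a bounded set depending on $R$. Define the Lipschitz function
\[
\rho_g(z,J)=\min_{0\le t\le T}\dist(J,\ell_t(z)).
\]
By \eqref{proj}, it vanishes exactly when $\jmath J$ is normal to the sky of a point of $\gamma_z$.

Changing variables in \eqref{der}, we get
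\begin{equation}\label{osc}
\F_\lambda(S_g'b)(z,J)=r^{1-2n}\int_0^T\!\!\int_{\R^n}\!\int_{S^{n-1}}e^{-i\lambda\varphi}\,\psi\,B_tV'\,\d\theta\,\d x\,\d t,
\end{equation}
where
\[
\varphi=\langle\jmath J,\phi_t^{-1}(x,\theta)-z\rangle,\qquad
\psi=\chi\big(|\phi_t^{-1}(x,\theta)-z|/r\big)\,|\det\d\phi_t^{-1}|.
\]

\begin{proposition}\label{pr_upper}
Let $g\in\B_R$ and let $\lambda$ be large. If $\rho_g(z,J)\ge\lambda^{-\delta/4}$, then
\[
|\F_\lambda S_g(z,J)|\le C\lambda^{-(2k-3)(1-\delta)}.
\]
\end{proposition}

\begin{proof}
Put $\mu=1/r=\lambda^{1-\delta}$. Let $g_\mu$ be the mollification of $g$ at scale $1/\mu$ by a kernel whose moments of orders $1,\dots,k-1$ vanish, and let $b=g-g_\mu$. Then $\|b\|_{C^j}\le C\mu^{j-k}$ for $j\le k$. By \eqref{taylor},
\[
S_g=S_{g_\mu}+S'_{g_\mu}b+O(\mu^{3-2k}).
\]
It remains to show that the first two terms contribute $O(\lambda^{-\infty})$.

The derivatives of order $j\ge1$ of $V_{g_\mu}$ are $O(\mu^{j-1})$. By the chain rule, Gronwall's inequality and induction on $j$, the same holds for the flow of $g_\mu$ between any two times. In $\F_\lambda S_{g_\mu}$ the phase has a gradient of length close to one. Each integration by parts therefore gains the factor $\mu/\lambda=\lambda^{-\delta}$.

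For the second term use \eqref{osc} with the background $g_\mu$. On the support of $\psi$, the derivative $\p_\theta\phi_t^{-1}$ maps onto a subspace of $\R^{2n}$ that is within $C(r+\mu^{2-k})$ of $\ell_t(z)$. By \eqref{proj} and the hypothesis, $|\p_\theta\varphi|\ge c\lambda^{-\delta/4}$ there. We integrate by parts \emph{in $\theta$ only}. All $\theta$-derivatives of $V'$ are bounded, because $b$ depends only on $(t,x)$. Each derivative of $\psi$, $B_t$ or $\p_\theta\varphi$ costs at most a factor $\mu$. Thus each integration by parts gains $\lambda^{-1}\mu\lambda^{\delta/2}=\lambda^{-\delta/2}$.
\end{proof}

\subsection{Singularities on the skies}
Let $Y$ be the set of $y=(p,\theta,v)$ with $p=(t,x)\in\Omega$, $\theta\in S^{n-1}$ and $v\in\theta^\perp$ a unit vector. Set
\[
\Gamma_g(y)=(z,J),\qquad z=\phi_t^{-1}(x,\theta),\quad J=\frac{\d\phi_t^{-1}(0,v)}{|\d\phi_t^{-1}(0,v)|}.
\]
The map $\Gamma_g$ is Lipschitz. Its range consists of all $(z,J)$ with $|J|=1$, $J\in\ell_t(z)$ and $\gamma_z(t)\in\Omega$ for some $t$. We measure the size of the data near $\Gamma_g(y)$ by
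\[
\A_\lambda(g,y)=\sup\big\{|\F_\lambda S_g(z,J)|;\ |(z,J)-\Gamma_g(y)|<1/\lambda\big\}.
\]
This is a lower semicontinuous function of $g$. As a probe we use the bump
\[
b_{p,\lambda}(p')=\big(0,\ \chi(K\lambda|p'-p|)\Id\big),\qquad\|b_{p,\lambda}\|_{C^j}\asymp\lambda^j,
\]
where $K=K(R)$ is a large constant.

\begin{lemma}\label{lem_probe}
Let $\lambda$ be large, and let $y=(p,\theta_0,v)\in Y$ satisfy $\dist(p,\p\Omega)\ge\lambda^{-\delta}$. If both $g$ and $g+sb_{p,\lambda}$ belong to the closed set
\[
Z_\lambda(y)=\{g\in\B_R;\ \A_\lambda(g,y)\le\lambda^{-\sigma}\},
\]
then $|s|\le C\lambda^{n\delta-\sigma}$.
\end{lemma}

\begin{proof}
Write $b=b_{p,\lambda}$ and $(z,J)=\Gamma_g(y)$. We first prove that
\begin{equation}\label{lower}
|\F_\lambda(S'_gb)(z,J)|\ge c\lambda^{-n\delta}.
\end{equation}
The function $H'$ is $\chi(K\lambda|(t,x)-p|)$ times a positive function. Hence the integrand of \eqref{osc} is supported where $|(t,x)-p|\le1/(K\lambda)$ and $|\theta-\theta_0|\le Cr$. This set has volume $O(\lambda^{-n-1}r^{n-1})$, and
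\[
\int H'\psi\,\d\theta\,\d x\,\d t\ge c\lambda^{-n-1}r^{n-1}.
\]
At $(p,\theta_0)$ we have $\varphi=0$. We also have $\p_\theta\varphi=0$ there, because $J$ lies in the Lagrangian space $\ell_t(z)$. On the support, therefore, $|\lambda\varphi|\le C/K+C\lambda r^2\le1$.

The functional $\omega(J,\d\phi_t^{-1}\,\cdot\,)$ on the contact plane has norm at least $c$ and vanishes on $\{0\}\times\theta_0^\perp$. It follows that $\eta=\Pi_{\theta_0}\p_x\varphi(p,\theta_0)$ satisfies $|\eta|\ge c$. In the part of \eqref{osc} containing $\p_xH'$, integrate by parts in $x$. The integrand becomes
\[
-i\lambda\,e^{-i\lambda\varphi}H'\psi\,B(0,\eta)+O(r^{-1}+\lambda r),
\]
where $B$ is the value of $B_t$ at $(p,\theta_0)$. Now $|B(0,\eta)|\ge c$ and $\operatorname{Re}e^{-i\lambda\varphi}\ge\cos1$, while the error is $o(\lambda)$. So \eqref{osc} has modulus at least $cr^{1-2n}\lambda^{-n}r^{n-1}=c\lambda^{-n\delta}$. This proves \eqref{lower}.

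Since both metrics lie in $\B_R$, we have $|s|\le C\lambda^{-k}$. Then $|\Gamma_{g+sb}(y)-\Gamma_g(y)|\le C\lambda^{2-k}<1/\lambda$, so $(z,J)$ is admissible in the suprema defining both $\A_\lambda(g,y)$ and $\A_\lambda(g+sb,y)$. By \eqref{taylor} and \eqref{lower},
\[
2\lambda^{-\sigma}\ge|\F_\lambda(S_{g+sb}-S_g)(z,J)|\ge c|s|\lambda^{-n\delta}-Cs^2\lambda^3\ge\tfrac c2|s|\lambda^{-n\delta}.
\]
The last step uses $|s|\lambda^3\le C/\lambda$ and $n\delta<1$.
\end{proof}

We call $g$ \emph{rough} if for every $y\in Y$ there are $y_j\to y$ and $\lambda_j\to\infty$ with $\A_{\lambda_j}(g,y_j)>\lambda_j^{-\sigma}$.

For each large $\lambda$, fix a $C\lambda^{-\delta}$-dense set $Y_\lambda\subset Y$ all of whose elements satisfy $\dist(p,\p\Omega)\ge\lambda^{-\delta}$. Since $\Omega$ is convex and $\dim Y=3n-2$, we can do this with $\#Y_\lambda\le C\lambda^{3n\delta}$.

\begin{proposition}\label{pr_rough}
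(a) The rough metrics contain a residual subset of $\G^k$.

(b) For a Gaussian metric, almost surely there is $\lambda_0$ such that
\begin{equation}\label{unif}
\A_\lambda(g,y)>\lambda^{-\sigma}\quad\text{for all $\lambda=2^j\ge\lambda_0$ and all $y\in Y_\lambda$}.
\end{equation}
In particular, it is almost surely rough.
\end{proposition}

\begin{proof}
(a) For fixed $R$, $y$ and $j$, the set $\bigcap_{\lambda\ge j}Z_\lambda(y)$ is closed. Suppose that it had an interior point $g$. Then it would contain $g+c\lambda^{-k}b_{p,\lambda}$ for some $c>0$ and all large $\lambda$. This contradicts Lemma~\ref{lem_probe}, as $\sigma-n\delta>k$. Remove these nowhere dense sets for all integers $R$, $j$ and all $y$ in a countable dense subset of $Y$. The remaining metrics are rough.

(b) By \eqref{CM}, $\|b_{p,\lambda}\|_{\rm CM}\le C\lambda^\nu$. Apply \eqref{split} with $N=1$ and $b_1$ proportional to $b_{p,\lambda}$, and condition on $g'$. By Lemma~\ref{lem_probe}, the probability of $Z_\lambda(y)$ is at most $C\lambda^{n\delta-\sigma+\nu}$. By \eqref{par}, the union over $y\in Y_\lambda$ has probability at most $C\lambda^{-n\delta}$. The Borel--Cantelli lemma, applied for each integer $R$, gives \eqref{unif}.
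\end{proof}

\begin{corollary}\label{cor_incl}
Let $g,\tilde g\in\G^k$, with $g$ rough, and suppose that $S_g=S_{\tilde g}$ near $z$. If $\gamma_z(t)\in\Omega$, then $\ell_t(z)=\tilde\ell_{t'}(z)$ for some $t'\in[0,T]$.
\end{corollary}

\begin{proof}
Let $J\in\ell_t(z)$ be a unit vector. By roughness, there are $(z_j,J_j)\to(z,J)$ and $\lambda_j\to\infty$ with
\[
|\F_{\lambda_j}S_{\tilde g}(z_j,J_j)|=|\F_{\lambda_j}S_g(z_j,J_j)|>\lambda_j^{-\sigma}.
\]
By Proposition~\ref{pr_upper} for $\tilde g$ and by \eqref{par}, $\rho_{\tilde g}(z_j,J_j)\to0$. Hence $\rho_{\tilde g}(z,J)=0$. Now apply Lemma~\ref{lem_union}(b) with $\eps=0$.
\end{proof}

\subsection{From the tangent spaces to the skies}
Given two metrics and a $C^2$ function $\tau(z,t)$, define
\begin{equation}\label{P}
P(t,x,\theta)=\tilde\gamma_z(\tau(z,t)),\qquad z=\phi_t^{-1}(x,\theta).
\end{equation}
This assigns a point of the second spacetime to each ray through $(t,x)$. The next lemma shows that the point does not depend on the ray. The hypothesis $n\ge3$ is essential here.

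\begin{lemma}\label{lem_sky}
(a) If $\ell_t(z)=\tilde\ell_{\tau(z,t)}(z)$ on an open set of pairs $(z,t)$, then $\p_\theta P=0$ at the corresponding points.

(b) Let $g,\tilde g\in\B_R$, let $\tau$ be given by \eqref{tau}, and let $\eps\ge0$ be small. If
\begin{equation}\label{match}
\dist(\ell_t(z),\tilde\ell_{\tau(z,t)}(z))\le\eps\qquad\text{on }\M\times[0,T],
\end{equation}
then $|\p_\theta P|\le C\eps^{1/2}$.
\end{lemma}

\begin{proof}
Fix $(t,x)$ and regard all quantities as functions on the sphere $S^{n-1}_\theta$. Let $U=\dot{\tilde\gamma}_z(\tau)$. Then
\begin{equation}\label{dP}
\d P=U\,\d\tau+E,
\end{equation}
where the vector valued one-form $E$ is obtained by differentiating $\tilde\gamma_z(\tau)$ in $z$ only. The range of $\d z$ is $\ell_t(z)$, and the kernel of $\p_z\tilde\gamma_z(\tau)$ is $\tilde\ell_\tau(z)$. Thus $E=0$ in case (a), where we put $\eps=0$ below. In case (b), $E$ is $O(\eps)$ and is bounded in $C^2$, so its exterior derivative is $O(\eps^{1/2})$. The exterior derivative of \eqref{dP} gives
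\[
\d U\wedge\d\tau=O(\eps^{1/2}).
\]

Since $n-1\ge2$, there is a unit tangent vector $v$ with $\d\tau(v)=0$. The derivative of $(\tilde x,\tilde\theta)=\tilde\phi_\tau(z)$ along $v$ is $\d\tilde\phi_\tau\,\d z(v)$. It has length at least $c$, and its $\tilde x$ component is $O(\eps)$. Hence $|\d\tilde\theta(v)|\ge c$. Now $U=(1,\p_\xi\tilde H(\tau,\tilde x,\tilde\theta))$, and $\p_\xi^2\tilde H$ is positive definite on $\tilde\theta^\perp$. Therefore $|\d U(v)|\ge c$. For any unit $v'$ we have $(\d U\wedge\d\tau)(v,v')=\d U(v)\,\d\tau(v')$. We conclude that $\d\tau=O(\eps^{1/2})$, and \eqref{dP} finishes the proof.
\end{proof}

\begin{proposition}\label{pr_conf}
Under the hypotheses of Lemma~\ref{lem_sky}(b), fix $\theta_0\in S^{n-1}$ and set $\Psi=P(\cdot,\theta_0)$. Then $\Psi$ is a $C^{k-2}$ diffeomorphism of the slab $[0,T]\times\R^n$, and
\[
|\Psi-P|\le C\eps^{1/2},\qquad|\Psi^*\tilde g-m\,g|\le C\eps^{1/4},
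\]
with a continuous function $m\ge1/C$.
\end{proposition}

\begin{proof}
The first bound follows from Lemma~\ref{lem_sky}, since the sphere is connected. The second derivatives of $P$ are bounded, so $\Psi-P=O(\eps^{1/4})$ in $C^1$ as a function of $(t,x,\theta)$.

The map $(t,x,\theta)\mapsto(\tau,\tilde\phi_\tau(z))$ is a diffeomorphism of $[0,T]\times\M$ whose inverse has a bounded differential. Hence $\d P$ is uniformly surjective. As $\p_\theta P$ is small, $\d\Psi$ is uniformly invertible. The map $\Psi$ preserves the interior of the slab and each of its boundary components, and it is the identity for large $|x|$. It is therefore a covering of the slab, and hence a diffeomorphism.

Differentiating $P(t,\phi_t(z))=\tilde\gamma_z(\tau(z,t))$ in $t$ gives
\[
\d\Psi\,\dot\gamma_z(t)=\p_t\tau\,\dot{\tilde\gamma}_z(\tau)+O(\eps^{1/4}).
\]
So $\Psi^*\tilde g$ is $O(\eps^{1/4})$ on the null vectors of $g$ with time component one. The only quadratic forms that vanish on these vectors are the multiples of $g$. It follows that $\Psi^*\tilde g=mg+O(\eps^{1/4})$. Finally, $m\ge1/C$, because $\Psi^*\tilde g$ is uniformly nondegenerate and has the same signature as $g$.
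\end{proof}

\subsection{Conclusions}
We can now prove the main result.

\begin{theorem}\label{thm_main}
Let $n\ge3$ and $k\ge4$. The following holds for all $g$ in a residual subset of $\G^k$, and almost surely for every Gaussian metric $g$.

If $\tilde g$ is any metric in $\G^k$ with $S_{\tilde g}=S_g$, then there are a $C^{k-2}$ diffeomorphism $\Psi$ of $\R^{1+n}$, equal to the identity outside $\Omega$, and a function $m>0$ such that $\Psi^*\tilde g=m\,g$.
\end{theorem}

\begin{proof}
Fix a countable dense set $\M_0\subset\M$. By Lemma~\ref{lem_inj} and Proposition~\ref{pr_rough}, we may assume that $g$ is rough and that $t\mapsto\ell_t(z)$ is injective for all $z\in\M_0$.

Let $S_{\tilde g}=S_g$. Every $\ell_t(z)$ equals some $\tilde\ell_{t'}(z)$. This is Corollary~\ref{cor_incl} if $\gamma_z(t)\in\Omega$, and Lemma~\ref{lem_out} otherwise. Lemma~\ref{lem_out} also gives $\Theta=\tilde\Theta$. By Lemma~\ref{lem_wind},
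\[
\ell_t(z)=\tilde\ell_{\tau(z,t)}(z)
\]
for $z\in\M_0$, and then for all $z$ by continuity. Proposition~\ref{pr_conf} with $\eps=0$ provides $\Psi=P$ with $\Psi^*\tilde g=mg$. By Lemma~\ref{lem_out}, $\Psi$ is the identity on the part of the slab outside $\Omega$. We extend it by the identity to $\R^{1+n}$.
\end{proof}

\section{H\"older stability}\label{sec_stab}

By \eqref{unif}, a Gaussian metric is rough at all small scales, and not only along a subsequence. Data known with a small error can therefore still be tested at a frequency that is a negative power of that error.

\begin{theorem}\label{thm_stab}
Let $n\ge3$, $k\ge4$, and let $g$ be a Gaussian metric. There is $\alpha=\alpha(n,k,\nu)>0$ such that the following holds almost surely.

Suppose that no two points of a light ray $\gamma_z|_{[0,T]}$ of $g$ are conjugate with multiplicity $n-1$; for instance, suppose that there are no conjugate points. Then for each $R$ there is $C=C(g,R)$ such that, for every $\tilde g\in\B_R$, there are a diffeomorphism $\Psi$ of $M=[0,T]\times\R^n$ and a function $m\ge1/C$ with
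\[
\|\Psi^*\tilde g-m\,g\|_{L^\infty(M)}+\|\Psi-\Id\|_{L^\infty(M\setminus\Omega)}\le C\|S_{\tilde g}-S_g\|_{L^\infty}^{\alpha}.
\]
\end{theorem}

\begin{proof}
Assume \eqref{unif}, and enlarge $R$ so that $g\in\B_R$. Let $d=\|S_{\tilde g}-S_g\|_{L^\infty}$. The case $d=0$ is Theorem~\ref{thm_main}. If $d$ is bounded below, $\Psi=\Id$ and $m=1$ will do. So let $d>0$ be small, choose a dyadic $\lambda\asymp d^{-1/(\sigma+1)}$, and put $\eps=\lambda^{-\delta/4}$. Then $d^{1/2}\le\eps$ and
\[
|\F_\lambda(S_{\tilde g}-S_g)|\le Cd\le\lambda^{-\sigma}/2.
\]

By \eqref{unif}, for each $y\in Y_\lambda$ there is $(z,J)$ within $1/\lambda$ of $\Gamma_g(y)$ with $|\F_\lambda S_{\tilde g}(z,J)|>\lambda^{-\sigma}/2$. By Proposition~\ref{pr_upper}, $\rho_{\tilde g}(z,J)<\eps$. Since $\rho_{\tilde g}$ and $\Gamma_g$ are Lipschitz, $\rho_{\tilde g}\circ\Gamma_g\le C\eps$ on all of $Y$. By Lemma~\ref{lem_union}(b), each $\ell_t(z)$ with $\gamma_z(t)\in\Omega$ is within $C\eps$ of some $\tilde\ell_{t'}(z)$. By Lemma~\ref{lem_out} the same is true when $\gamma_z(t)\notin\Omega$, and $|\Theta-\tilde\Theta|\le C\eps$.

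The hypothesis on conjugate points says that all the curves $t\mapsto\ell_t(z)$ are injective. They are then bi-Lipschitz uniformly in $z$, since they are Minkowskian for $z$ outside a compact set. Lemma~\ref{lem_wind} gives \eqref{match} with $C\eps$ in place of $\eps$. Proposition~\ref{pr_conf} bounds the first norm in the statement by $C\eps^{1/4}$. Together with Lemma~\ref{lem_out}, it bounds the second by $C\eps^{1/2}$. We may take $\alpha=\delta/(16(\sigma+1))$.
\end{proof}

\section{Applications}\label{sec_app}

\subsection{Partial data}
Corollary~\ref{cor_incl} is local in the space of rays. So is the passage to a conformal map, if there are no conjugate points.

\begin{lemma}\label{lem_local}
Let $W$ be an open set of pairs $(z,t)$. Suppose that for each of them the ray $\tilde\gamma_z$ has no conjugate points on $[0,T]$, and $\ell_t(z)=\tilde\ell_\tau(z)$ for some $\tau\in[0,T]$. Then $\tau=\tau(z,t)$ is unique, and $(z,t)\mapsto(z,\tau)$ is a local diffeomorphism. Near each point of $W$ there is a local conformal diffeomorphism $\Psi$ with
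\[
\Psi(\gamma_z(t))=\tilde\gamma_z(\tau(z,t)).
\]
\end{lemma}

\begin{proof}
The absence of conjugate points makes $\tau$ unique, and then continuous by compactness of $[0,T]$. Both curves of Lagrangian subspaces are immersed. The implicit function theorem, applied to one coordinate on the Grassmannian, shows that $\tau$ is as smooth as these curves and that $\p_t\tau\ne0$. By Lemma~\ref{lem_sky}(a), the submersion $P$ in \eqref{P} is locally independent of $\theta$. It thus defines a local diffeomorphism $\Psi$. The form $\Psi^*\tilde g$ vanishes on an open part of each light cone of $g$, so it is a multiple of $g$.
\end{proof}

Combining this with Corollary~\ref{cor_incl}, we obtain the following.

\begin{corollary}
Let $g,\tilde g\in\G^k$, with $g$ rough. Suppose that $S_g=S_{\tilde g}$ on an open set $\mathcal U\subset\M$, and that the rays $\tilde\gamma_z$, $z\in\mathcal U$, have no conjugate points. Then $g$ is conformal to a pullback of $\tilde g$ near every point of $\Omega$ that lies on a ray $\gamma_z$ with $z\in\mathcal U$.
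\end{corollary}

The set $\mathcal U$ may be arbitrarily small.

\subsection{An unknown source in an unknown spacetime}
The singularities may also be supplied by the function being integrated, and the metric can then be smooth. For $j=1,2$, let $g_j$ be a smooth Lorentzian metric on $M_j=\R\times N_j$ for which $\d t$ is timelike. Here $N_j$ is any manifold of dimension $n\ge3$. Consider open families of light rays $\gamma_z^j:[0,T]\to M_j$, $z\in\mathcal U$, parameterized by $t$, that induce the same contact structure on $\mathcal U$. This is the situation when the spacetimes share an open region occupied by observers, and $z$ labels a ray by its position and direction in that region. For compactly supported distributions $f_j$ on $(0,T)\times N_j$ and smooth nowhere vanishing weights $\kappa_j$, the data are the weighted light ray transforms
\[
L_jf_j(z)=\int_0^T\kappa_j(z,t)f_j(\gamma_z^j(t))\,\d t,\qquad z\in\mathcal U.
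\]

We use two facts from \cite[Section~3]{LOSU20}, in which we drop the index $j$. The canonical relation of $L$ takes a covector $\xi$ conormal to $\gamma_z$ at $\gamma_z(t)$ to the covector $\zeta=\langle\xi,\p_z\gamma_z(t)\,\cdot\,\rangle$ at $z$. For fixed $(z,t)$, these $\zeta$ fill the annihilator of $\ell_t(z)$.
\begin{itemize}
\item[(i)] Every element of $\WF(Lf)$ comes in this way from an element of $\WF(f)$.
\item[(ii)] If $\gamma_z$ has no conjugate points and $\xi\in\WF(f)$ is spacelike, then $\zeta\in\WF(Lf)$.
\end{itemize}
Fact (ii) follows from \cite[Theorem~3.1]{LOSU20}, in whose proof the cutoff can be supported in any conic neighborhood of $\zeta$.

Let $\Omega_j$ be the set of interior points of $\supp f_j$ that lie on one of the rays $\gamma_z^j$.

\begin{theorem}\label{thm_source}
For $j=1,2$, suppose that the rays $\gamma^j_z$ have no conjugate points and that $\WF(f_j)$ contains all spacelike covectors over $\Omega_j$. Suppose that
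\[
\WF(L_1f_1)=\WF(L_2f_2).
\]
Then each point of $\Omega_1$ has a neighborhood conformally diffeomorphic to an open subset of $\Omega_2$. If, moreover, the set of $z\in\mathcal U$ whose ray passes through $p$ is connected for every $p\in\Omega_j$, $j=1,2$, then there is a conformal diffeomorphism $(\Omega_1,g_1)\to(\Omega_2,g_2)$ taking $\gamma_z^1\cap\Omega_1$ to $\gamma_z^2\cap\Omega_2$ for all $z$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem_union} is linear algebra, and the positivity in Lemma~\ref{lem_pos} and the proofs of Lemmas~\ref{lem_sky}(a) and \ref{lem_local} are local. They therefore apply in the present setting. Let $W_j=\{(z,t);\ \gamma_z^j(t)\in\Omega_j\}$, and let $(z,t)\in W_1$. The spacelike conormals to a light ray are dense among all of its conormals. By (ii), $\WF(L_1f_1)$ contains every nonzero covector annihilating $\ell^1_t(z)$. By (i), each of these covectors annihilates $\ell^2_\tau(z)$ for some $\tau$ with $\gamma_z^2(\tau)\in\supp f_2$.

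A covector whose restriction to the contact plane is $\omega(J,\cdot)$ annihilates a Lagrangian subspace exactly when $J$ belongs to it. Hence $\ell_t^1(z)$ is covered by these spaces $\ell_\tau^2(z)$. By Lemma~\ref{lem_union}(a) only finitely many of them meet it nontrivially, so it equals one of them.

Lemma~\ref{lem_local} now applies on $W_1$. The map $(z,t)\mapsto\gamma_z^2(\tau(z,t))$ is open and takes values in $\supp f_2$, hence in $\Omega_2$. This proves the first claim. By symmetry and the uniqueness of $\tau$, the map $(z,t)\mapsto(z,\tau)$ is a diffeomorphism $W_1\to W_2$. If the fibers of $W_j\to\Omega_j$ are connected, Lemma~\ref{lem_sky}(a) shows that this map and its inverse take fibers into fibers. The local conformal maps then fit together to a diffeomorphism $\Omega_1\to\Omega_2$.
\end{proof}

Neither the source nor the weight has to be known. Once the conformal class is found, (i) and (ii) locate the spacelike singularities of any other source observed along the same rays.

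\subsection{A time dependent sound speed}
A medium with sound speed $c(t,x)$ corresponds to $g=-\d t^2+c^{-2}\d x^2$, that is, to $\beta=0$ and $a=c^2\Id$. The linearization of the travel times of such a medium is computed in \cite[Section~5.2]{LOSU20}. The perturbations used in Lemmas~\ref{lem_inj} and \ref{lem_probe} preserve this class of metrics. Consequently, Theorems~\ref{thm_main} and \ref{thm_stab} hold, with the same proofs, when residual sets and Gaussian measures are taken in the space of $C^k$ functions $c^2$ equal to one outside $\Omega$. The competitor $\tilde g$ may still be any metric in $\G^k$. Thus the scattering relation determines the acoustic metric of a typical $C^k$ time dependent medium, up to the gauge in \eqref{1.1}.

\end{document}
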